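\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}

\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Claim}[equation]{Claim}

\numberwithin{equation}{section}

\title[Morse resolution by the maximum principle]{Morse resolution of cylindrical singularities by the maximum principle}
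\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a new proof of the Morse resolution theorem of Bamler, Schulze and Wang for compact mean curvature flows with multiplicity-one cylindrical singularities.
It uses neither the classification of ancient asymptotically cylindrical flows nor the mean-convex neighborhood theorem.
The convexity needed near the singular set is derived directly from the maximum principle.
The resolution is then obtained from a regularized minimum of the arrival function and finitely many quadratic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

A cylindrical singularity of mean curvature flow should change the topology of the hypersurface by surgery.
Results in this direction were obtained by White~\cite{WhiteTop} and Sz\'ekelyhidi~\cite{Szekelyhidi} for mean-convex flows, and by Sun--Wang--Xue~\cite{SWX} for nondegenerate singularities.
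Bamler--Schulze--Wang~\cite{BSW} recently proved a general statement: if all singularities are cylindrical, then the spacetime track can be smoothed near its singular set so that time becomes a Morse function, with the index bound that the cylinders predict.

Their argument is short because it quotes the work of Bamler--Lai~\cite{BamlerLai1,BamlerLai2}, two long papers that classify all ancient asymptotically cylindrical flows and deduce the Mean Convex Neighborhood Conjecture.
Both the conjecture and the list of ancient flows are used in~\cite{BSW}.
The other proofs of the conjecture known to us~\cite{CHH,CHHW,ChoiHaslhofer} treat necks only, and also proceed by spectral analysis and classification.

Here we prove the theorem of~\cite{BSW}, in full generality, without any of this.
Beyond the basic theory of Brakke flows, we only need the classical description of smooth mean-convex shrinkers.
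The resolution itself is constructed in Section~\ref{sec_proof}, and Sections~\ref{sec_limits} and~\ref{sec_convex} take the place of~\cite{BamlerLai1,BamlerLai2}.

The idea is as follows.
Call a regular point bad if it violates a certain scale-invariant convexity inequality that holds on the cylinders.
If bad points accumulate at a singularity, we blow up at those whose regularity scale is locally almost \emph{largest}.
The limit may be singular, but it has no bad points above a fixed scale.
This allows us to slide it against its own time translates and conclude that it is mean-convex.
A noncollapsing estimate then shows that it satisfies the inequality everywhere with a better constant, which is a contradiction.
So near the singular set the flow has an arrival function with suitably convex level sets, and we cut off its singularities by quadratic polynomials.

Several ingredients are borrowed.
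The selection of points reverses the familiar one in~\cite{Perelman}.
The sliding is in the spirit of Caffarelli's passage from $\eps$-monotonicity to monotonicity~\cite{Caffarelli} and of White's distance arguments~\cite{WhiteSize}.
The noncollapsing estimate uses the two-point function of Andrews~\cite{Andrews} and the gradient term found by Brendle~\cite{Brendle}.
Brendle--Naff~\cite{BrendleNaff} used this term to prove that smooth convex ancient flows with cylindrical blow-down are noncollapsed; here it also carries us across the singular set.
Lemma~\ref{Lem_gain}(b) is a version of the curvature estimate of Haslhofer--Kleiner~\cite{HK}.
The gluing is Richberg's~\cite{Richberg,Demailly}, and the relation between partial convexity and the Morse index goes back to Sha~\cite{Sha} and Wu~\cite{Wu}.
From~\cite{BSW} we keep the idea of modifying only the time function, in spatial coordinates.

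\section{Statement of the result}

We write $\spt\MM$ and $\MM^{\sing}$ for the spacetime support and the singular set of a Brakke flow $\MM$, and $\pi$ and $\mathbf t$ for the projections of $\IR^{n+1}\times\IR$ to space and time.
The ball of radius $r$ about $q$ in the parabolic metric $\max\{|x-x'|,|t-t'|^{1/2}\}$ is denoted by $P(q,r)$.

\begin{Theorem}[Bamler--Schulze--Wang]\label{Thm_main}
Consider a compactly supported, unit-regular, integral Brakke flow $\MM$ of dimension $n$ in $\IR^{n+1}\times[0,T]$.
Assume that at times $0$ and $T$ it is regular and equal to a smooth embedded hypersurface of multiplicity one, possibly empty at time $T$.
Let $0\leq k_0\leq n-1$, and assume that each singular point has at least one tangent flow that is a multiplicity-one cylinder $\IR^k\times\IS^{n-k}$ with $k\leq k_0$.

If $\UU\subset\IR^{n+1}\times(0,T)$ is open and contains $\MM^{\sing}$, then every neighborhood of $\spt\MM$ contains a smooth embedded hypersurface $\XX\subset\IR^{n+1}\times[0,T]$ such that:
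\begin{enumerate}[label=\textup{(\alph*)}]
\item $\XX$ coincides with $\spt\MM$ outside $\UU$, and its boundary is the union of the slices of $\MM$ at times $0$ and $T$;
\item $\mathbf t|_\XX$ is a Morse function with distinct critical values and no critical points outside $\UU$;
\item the index of each critical point is at least $n-k_0+1$.
\end{enumerate}
\end{Theorem}

Thus the slices of $\XX$ move by isotopy except at finitely many times, at each of which a single handle of index at least $n-k_0+1$ is attached.

We next state what the construction needs to know about the flow.
At a regular point let $H=|\mathbf H|$ be the length of the mean curvature vector.
Where $H>0$ we use the normal $\nu=-\mathbf H/H$, denote the eigenvalues of $A=\nabla\nu$ by $\la_1\leq\ldots\leq\la_n$, and set
\[
 \sigma:=\la_1+\ldots+\la_{k_0+1}.
\]
Note that $\sigma>0$ implies $H\geq\sigma$.
In suitable orthonormal coordinates $(y,z)\in\IR^k\times\IR^{n+1-k}$, the support of a shrinking cylinder is the graph
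\begin{equation}\label{eq_cyl}
 t=-\frac{|z|^2}{2(n-k)}.
\end{equation}

\begin{Proposition}\label{Prop_convex}
In the setting of Theorem~\ref{Thm_main}, let $\MM^i$ be parabolic blow-ups of $\MM$ about a singular point that converge to the cylinder~\eqref{eq_cyl}, where $k\leq k_0$.
Then for large $i$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $H>0$ and $\sigma>0$ at all regular points of $\MM^i$ in $P(0,1)$;
\item $\spt\MM^i\cap P(0,1)$ is the graph $t=u_i(x)$ of a continuous function on the unit ball, and $u_i$ converges uniformly to the function in~\eqref{eq_cyl}.
\end{enumerate}
\end{Proposition}

This statement can also be deduced from~\cite{BamlerLai2}; what is new is its proof.

\section{Proof}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}, assuming Proposition~\ref{Prop_convex}]
By the proposition, the compact set $\MM^{\sing}$ has an open neighborhood $\VV\subset\UU$ in $\spt\MM$ on which $\pi$ is a local homeomorphism and whose regular points satisfy $H>0$ and $\sigma>0$.
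We use $\pi$ as local coordinates on $\VV$, which makes $\spt\MM$ a compact smooth manifold with boundary.
The function $u:=\mathbf t|_\VV$ is continuous.
At regular points it is smooth, with
\begin{equation}\label{eq_Hess}
 |\nabla u|=1/H,\qquad D^2u=-A/H\quad\text{on }(\nabla u)^\perp.
\end{equation}
Fix a compact neighborhood $\VV'\subset\VV$ of $\MM^{\sing}$.
Let $h>0$ be so small that for each $(x,t)\in\VV'$ the segment $\{x\}\times[t-2h,t+2h]$ lies in $\UU$ and contains no other point of $\spt\MM$.

Let $\Gamma$ be the open convex cone of symmetric forms on $\IR^{n+1}$ that have negative trace on every $(k_0+1)$-dimensional subspace.
It is preserved by adding negative semidefinite forms, and its elements have at least $n-k_0+1$ negative eigenvalues.

Put $\beta:=1/(4n^2)$, and let $q$ be a singular point, which we move to the origin for the moment.
For some arbitrarily small $r>0$, Proposition~\ref{Prop_convex}(b) gives a chart $\{|x|<r\}$ about $q$ in which $u$ differs from~\eqref{eq_cyl} by less than $\beta r^2/8$.
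On the closure of $\BB_q:=\{|x|<r/2\}$ set
\[
 Q_q:=-\frac{|z|^2}{2(n-k)}+\beta\Big(|x|^2-\frac{r^2}8\Big).
\]
Then $Q_q<u$ at $q$ and $Q_q>u$ on $\partial\BB_q$.
Moreover $D^2Q_q\in\Gamma$, because its trace on a $(k_0+1)$-plane is at most $-\frac1n+2n\beta<0$.
We take $r$ so small that $\ov{\BB_q}\subset\VV'$ and $|Q_q-u|<h/2$.
Choose finitely many such pairs $(\BB_j,Q_j)$, $1\leq j\leq m$, for which the sets $\BB_j\cap\{Q_j<u\}$ cover $\MM^{\sing}$.
Let $\BB:=\bigcup\BB_j$, and let $K$ be the complement of these sets in $\ov\BB$.

The set $K$ is compact and consists of regular points.
By~\eqref{eq_Hess}, at these points $D^2u$ has negative trace on every $(k_0+1)$-plane orthogonal to $\nabla u$.
So by compactness $D^2u-\Lambda\,\nabla u\otimes\nabla u\in\Gamma$ on an open neighborhood $W$ of $K$ in the regular set, if $\Lambda$ is large.
With $f(s):=-e^{-\Lambda s}$, it follows that $D^2(f\circ u)\in\Gamma$ on $W$ and $D^2(f\circ Q_j)\in\Gamma$ on $\BB_j$.

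For an even mollifier $\chi\geq0$ supported in $[-\delta,\delta]$, consider the regularized minimum
\[
 \min\nolimits_\delta(a_0,\ldots,a_m):=\int\min_j(a_j+s_j)\prod_j\chi(s_j)\,ds.
\]
It is smooth and concave, its partial derivatives are nonnegative with sum $1$, and it lies between $\min a_j-\delta$ and $\min a_j$.
An entry that exceeds another one by more than $2\delta$ can be omitted, and $\min_\delta(a_0)=a_0$.
On $\VV$ define
\[
 v:=\min\nolimits_\delta(f\circ u,f\circ Q_1,\ldots,f\circ Q_m),
\]
where the entry $f\circ Q_j$ is present only on $\BB_j$.
If $\delta$ is small, then $f\circ Q_j$ can be omitted near $\partial\BB_j$, and $f\circ u$ can be omitted near the compact set $\ov\BB\setminus W$.
So $v$ is smooth and equals $f\circ u$ near $\VV\setminus\BB$.
On $\ov\BB$ its Hessian is a convex combination of elements of $\Gamma$ plus a negative semidefinite form, so it lies in $\Gamma$.

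The critical set of $v$ is a compact subset of $\BB$.
After a $C^2$-small perturbation supported in $\BB$, the function $v$ is Morse with distinct critical values, and still $D^2v\in\Gamma$ on $\ov\BB$.
Set $\td u:=f^{-1}\circ v$ on $\VV$ and $\td u:=\mathbf t$ on the rest of $\spt\MM$.
This function has the same critical points and indices as $v$.
If $\delta$ and the perturbation are small, then $|\td u-\mathbf t|<h$.
By the choice of $h$, the immersion $(\pi,\td u)$ of $\spt\MM$ is then injective, and it maps $\BB$ into $\UU$.
It is the identity outside $\BB$, and $h$ can be taken arbitrarily small.
So its image is the required hypersurface $\XX$.
\end{proof}

\section{Limit flows}\label{sec_limits}

We use the following classical facts.
Here $N_t$ denotes the time-$t$ slice of the support of a flow $\NN$, and a \emph{shrinker} is a nonzero integral $n$-varifold that is stationary for the Gaussian area $(4\pi)^{-n/2}\int e^{-|x|^2/4}$.

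\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=*]
\item\label{F_cpt}
A sequence of unit-regular integral Brakke flows with locally uniformly bounded mass subconverges to such a flow.
The supports converge locally in the Hausdorff sense, and the convergence is smooth near regular points of the limit~\cite{Ilmanen,WhiteReg,SchulzeWhite}.
\item\label{F_mon}
Gaussian density ratios are monotone in the scale, and at least $1$ at points of the support.
Hence tangent flows, and blow-downs of flows of finite entropy, are given for $t<0$ by dilations of a shrinker, and every shrinker has Gaussian area at least $1$~\cite{Huisken,WhiteStrat}.
By comparison with spheres, each point of $N_t$ is within distance $\sqrt{2ns}$ of $N_{t-s}$.
\item\label{F_strat}
Suppose that the translations preserving the shrinker of a tangent flow form a space of dimension $d$.
Assign to the tangent flow the number $d+2$ if it is a static cone, and $d$ otherwise.
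The points at which all tangent flows have number at most $j$ form a set of parabolic Hausdorff dimension at most $j$~\cite{WhiteStrat}.
\item\label{F_shr}
A connected, smooth, properly embedded shrinker with polynomial volume growth and $H>0$ is a cylinder $\IR^k\times\IS^{n-k}$, $0\leq k<n$~\cite{Huisken}, \cite[Theorem~0.17]{CM}.
The Gaussian area of this cylinder is $\sqrt{2\pi/e}\in(\frac32,2)$ if $k=n-1$, and less than $\frac32$ otherwise~\cite{Stone}.
\end{enumerate}

Let $\FF$ be the set of nonempty limits of parabolic rescalings $r_i^{-1}(\MM-q_i)$, where $r_i\to0$ and $q_i$ converges to a singular point.
These flows are defined for all $t\in\IR$, and $\FF$ is closed under translations, dilations and nonempty limits.
By~\ref{F_mon} and~\ref{F_shr}, all their Gaussian density ratios are at most $\sqrt{2\pi/e}<2$.
We call a flow \emph{planar} if it is a static multiplicity-one hyperplane.
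By monotonicity and unit-regularity, a flow in $\FF$ is planar as soon as the shrinker of one of its blow-downs is a hyperplane.

Testing stationarity with constant vector fields shows that every shrinker of finite entropy satisfies
\begin{equation}\label{eq_center}
 \int x\,e^{-|x|^2/4}=0.
\end{equation}
So if the shrinker of a tangent flow of $\NN\in\FF$ lies in a half-space $\{\langle x,e\rangle\geq0\}$, then it lies in $e^\perp$.
It is then a multiplicity-one plane by the constancy theorem, and the point is regular.

The \emph{regularity scale} $\rho(q)$ at a point of the support is the supremum of all $r$ such that the flow is regular in $P(q,r)$ with $|A|\leq1/r$.
It vanishes exactly at singular points, is $1$-Lipschitz in the parabolic metric, and is finite on nonplanar flows in $\FF$.
It is continuous under convergence to a flow in $\FF$, by~\ref{F_cpt} and because the density bound prevents sheets from merging.
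In particular, flows in $\FF$ with $\rho(0)\to\infty$ subconverge smoothly to a planar flow.
So there is a $\theta\in(0,\frac14)$ with the following property.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=*,start=5]
\item\label{F_graph}
Let the origin be a regular point of a nonplanar flow in $\FF$, with tangent plane $\{x_{n+1}=0\}$, and let $r=\theta\rho(0)$.
In the box $\{|x'|,|x_{n+1}|<r,\ |t|<r^2\}$, the support is the graph of a smooth function $\phi$ on $\{|x'|<r,\ |t|<r^2\}$ with $|\nabla\phi|\leq1$.
\end{enumerate}

\begin{Lemma}\label{Lem_dim}
The singular sets of $\MM$ and of all flows in $\FF$ have parabolic, and hence Euclidean, Hausdorff dimension at most $n-1$.
\end{Lemma}

\begin{proof}
Since densities are less than $2$, a tangent flow at a singular point has $d\leq n-1$ in~\ref{F_strat}, and the only possible static cone with $d=n-1$ is the triple junction of half-planes.
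Its density is $\frac32$, so by~\ref{F_shr} it is not a tangent flow of $\MM$.
Hence $\MM^{\sing}$ has parabolic dimension at most $n$, and almost all of its time slices are $\mathcal H^{n-1}$-null.

Suppose that the triple junction belongs to $\FF$, and consider such a time slice of a nearby rescaling of $\MM$.
Take a unit $2$-disk that is centered on the edge of the junction and orthogonal to it.
After a small generic translation, the disk misses the singular set and is transverse to the slice.
The intersection is then a compact $1$-manifold with three boundary points, which is impossible.

So static cones with $d=n-1$ do not occur in $\FF$.
A static cone in $\FF$ with $d=n-2$ would therefore be regular away from its spine, so its link in $\IS^2$ would be a great circle and the cone a plane.
Now apply~\ref{F_strat}.
\end{proof}

In particular, regular points are dense in the supports of these flows, and in the shrinkers of their blow-downs.

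On the regular set we write $\square=\partial_t-\Delta$.
Recall that $\square x=0$, $\square\nu=|A|^2\nu$ and, in parallel orthonormal frames, $\square A=|A|^2A$.

\begin{Lemma}\label{Lem_gain}
There is a $c_0>0$ with the following property.
If $\NN\in\FF$ has $H>0$ on its regular set and $q$ is a regular point, then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $H(q)\geq(1+c_0)\inf_{P(q,\rho(q))}H$;
\item $H(q)\geq c_0/\rho(q)$, provided that $|A|\leq\sqrt n\,H$ on the regular set.
\end{enumerate}
\end{Lemma}

\begin{proof}
Otherwise take counterexamples with $c_0\to0$, normalized so that $q=0$ and $\rho(0)=1$, and pass to a limit $\NN$.
Near each regular point of $\NN$ the scalar mean curvature does not change sign.
So if it vanishes at such a point, then the flow is locally static at earlier times, by the strong maximum principle.

We claim that $A=0$ in a backward neighborhood of the origin.
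In case~(b) this follows from $H(0)=0$.
In case~(a), the functions $h_i:=H/\inf_{P(0,1)}H$ on the counterexamples satisfy $h_i\geq1$, $\square h_i\geq|A|^2$ and $h_i(0)\to1$.
Solve $\square\psi_i=|A|^2$ on a backward graphical neighborhood of fixed size, with zero values on the parabolic boundary.
Then $0\leq\psi_i\leq h_i-1$, and a subsequence converges to a solution $\psi\geq0$ of $\square\psi=|A|^2$ with $\psi(0)=0$.
So $\psi$ and $A$ vanish.

Thus $\NN$ agrees with a static hyperplane $\Pi$ in a backward neighborhood of the origin.
By Lemma~\ref{Lem_dim}, for almost every $\xi\in\Pi$ the ray $\{(s\xi,-s):s\geq0\}$ misses the singular set.
Agreement with $\Pi$ in a backward neighborhood propagates along such a ray, by the first paragraph and the analyticity of minimal hypersurfaces.
Hence $\Pi\times(-\infty,0]\subset\spt\NN$, and the shrinker $\Sigma$ of a blow-down contains $\Pi$.
The varifold $\Sigma-\Pi$ is zero, since otherwise it would be a shrinker of Gaussian area less than $1$.
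So $\NN$ is planar, contradicting $\rho(0)=1$.
\end{proof}

At a regular point of a nonplanar $\NN\in\FF$ define
\[
 \mu(x,t):=\sup_{y\in N_t\setminus\{x\}}\frac{2\,|\langle x-y,\nu(x,t)\rangle|}{|x-y|^2},
\]
where $\nu$ is either unit normal.
This function is upper semicontinuous, and $\max|\la_i|\leq\mu\leq C/\rho$ by~\ref{F_graph}.

\begin{Lemma}\label{Lem_mu}
Let $\Phi>0$ be a smooth function with $\Phi\geq\mu$ in a backward neighborhood of a regular point $q=(x,t)$ and $\Phi(q)=\mu(q)$.
Then $\square\log\Phi\leq|A|^2$ at $q$.
\end{Lemma}

\begin{proof}
We must show that $\square\Phi-|A|^2\Phi\leq-|\nabla\Phi|^2/\Phi$ at $q$.
We are free to reverse $\nu$.
Let $e_i$ be principal directions at $q$, and note that $0\leq\Phi-\la_i\leq2\Phi$.

Suppose first that $\Phi(q)>\max|\la_i|$; this case is the computation of~\cite{Brendle}.
The supremum is attained at some $y\neq x$.
So for a suitable sign of $\nu$, the function $Z:=\frac12\Phi|x-y|^2-\langle x-y,\nu\rangle$ is nonnegative up to time $t$ and vanishes at $(x,y,t)$.
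This means that the flow avoids a smoothly moving open ball, whose boundary at time $t$ passes through $x$ and $y$.
By the remark after~\eqref{eq_center}, the point $(y,t)$ is regular.
Its tangent plane is that of the ball, so it has the orthonormal basis $e_i-2\omega_i\omega$, where $\omega=\frac{x-y}{|x-y|}$ and $\omega_i=\langle\omega,e_i\rangle$.
In the corresponding normal coordinates, $\partial_{x_i}Z=0$ gives $|x-y|\nabla_i\Phi=-2(\Phi-\la_i)\omega_i$.
Therefore
\begin{align*}
 0&\geq\Big(\partial_t-\sum_i(\partial_{x_i}+\partial_{y_i})^2\Big)Z\\
 &=\tfrac12|x-y|^2(\square\Phi-|A|^2\Phi)-4\sum_i(\Phi-\la_i)\omega_i^2-4|x-y|\sum_i\omega_i\nabla_i\Phi\\
 &=\tfrac12|x-y|^2\Big(\square\Phi-|A|^2\Phi+2\sum_i\frac{(\nabla_i\Phi)^2}{\Phi-\la_i}\Big),
\end{align*}
and we conclude using $\Phi-\la_i\leq2\Phi$.

Otherwise we may assume that $\Phi(q)=\la_n$.
Put $e=e_n$.
Along the geodesic from $x$ in direction $e$, the quotient defining $\mu$ equals $\la_n+\frac s3\nabla_eA(e,e)+O(s^2)$, so $\nabla_eA(e,e)=0$.
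The tensor $B:=\Phi g-A\geq0$ has the null vector $e$ at $q$, so $\nabla\Phi=\nabla A(e,e)$ there.
With the Codazzi equations, these two identities give $\nabla_eB(e,\cdot)=-\nabla\Phi$.
Extend $e$ to a vector field $V$ such that, at $q$, we have $\nabla_eV=\xi:=\nabla\Phi/(2\Phi)$ and $\nabla_{e_i}V=0$ for $i<n$.
Then at $q$
\begin{align*}
 0\geq\square\big(B(V,V)\big)&=\square\Phi-|A|^2\Phi+4\langle\nabla\Phi,\xi\rangle-2B(\xi,\xi)\\
 &\geq\square\Phi-|A|^2\Phi+|\nabla\Phi|^2/\Phi.\qedhere
\end{align*}
\end{proof}

\section{Convexity near the singular set}\label{sec_convex}

We now prove Proposition~\ref{Prop_convex}.
Set $c:=c_0/(2n)$.
A regular point is \emph{good} if $H>0$ and $\sigma\geq c/\rho$ there, and \emph{bad} otherwise.
A cylinder in $\FF$ with $k\leq k_0$ satisfies $\sigma\geq H/n\geq2c/\rho$, by Lemma~\ref{Lem_gain}(b).
We call $\NN\in\FF$ \emph{admissible} if it is nonplanar and all its points with $\rho>1$ are good.
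Nonplanar limits of admissible flows are admissible.
Our aim is to show that admissible flows also satisfy $\sigma\geq2c/\rho$.

\begin{Claim}\label{Cl_graph}
Suppose that a sequence of blow-ups of $\MM$, or of flows in $\FF$, converges to the cylinder~\eqref{eq_cyl}, and that all their regular points in $P(0,1)$ are good.
Then they satisfy assertion~\textup{(b)} of Proposition~\ref{Prop_convex}.
\end{Claim}

\begin{proof}
Let $Y$ be the part of the support in $P(0,1)$.
Far enough along the sequence, $\pi$ is a proper map from $Y$ to the unit ball $B_1$, and $\rho\leq2$ on $Y$.
So at regular points $H\geq c/2$, and $\pi$ is a local diffeomorphism there.
The image $E\subset B_1$ of the singular points is relatively closed, and it has codimension at least $2$ by Lemma~\ref{Lem_dim}.
Hence $\pi$ is a covering over the connected set $B_1\setminus E$.
It has one sheet, by smooth convergence away from the axis.
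The resulting function $u$ satisfies $|\nabla u|=1/H\leq2/c$.
Since almost every segment misses $E$, it has a Lipschitz extension to $B_1$.
The graph of the extension is all of $Y$, because regular points are dense and $\pi$ is open near them.
Uniform convergence follows from~\ref{F_cpt}.
\end{proof}

\begin{Claim}\label{Cl_blowdown}
Every blow-down of an admissible flow is a multiplicity-one cylinder with $k\leq k_0$.
\end{Claim}

\begin{proof}
The blow-down is nonplanar and all its regular points are good.
So at regular points of its shrinker we have $c/\rho\leq H\leq|x|/2$.
These points are dense and $\rho$ is continuous, so $\rho$ has no zeros on the shrinker, which is therefore smooth.
It is connected because its Gaussian area is less than $2$.
By~\ref{F_shr} it is a cylinder, and $\sigma>0$ forces $k\leq k_0$.
\end{proof}

\begin{Claim}\label{Cl_slide}
For every admissible $\NN$ there is a $\kappa>0$ such that $H\geq\kappa$ at all regular points with $\rho\leq1$.
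\end{Claim}

\begin{proof}
For $q=(x,t)\in\spt\NN$ and $s>0$ let $d_s(q):=\dist(x,N_{t-s})$.
At regular points $d_s/s\to H$ as $s\to0$.
If $\rho(q)>2$, then all points of the graph in~\ref{F_graph} are good, so $|\partial_t\phi|\geq c/(2\rho(q))$ there.
Hence
\begin{equation}\label{eq_large_scale}
 d_s(q)\geq\frac{c\,s}{3\rho(q)}\qquad\text{if }\rho(q)>2\text{ and }s<\theta^2\rho(q)^2.
\end{equation}
For large $R>2$ set $s_0:=\theta^2R^2/2$, $\kappa:=c/(6R)$ and
\[
 D(s):=\inf\{d_s(q): q\in\spt\NN,\ \rho(q)\leq2R\}.
\]

We can choose $R$ so that $D(s_0)>0$.
Otherwise we rescale by $R^{-1}$ about almost minimizing points and let $R\to\infty$.
The limit is nonplanar, all its regular points are good, and its support contains both $(0,0)$ and $(0,-\theta^2/2)$.
This is impossible, by Claim~\ref{Cl_blowdown} and Claim~\ref{Cl_graph} applied to a blow-down sequence of the limit.

We will show that
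\begin{equation}\label{eq_gap}
 D(s)=0\quad\text{or}\quad D(s)\geq\kappa s\qquad\text{for every }s\in(0,s_0].
\end{equation}
By~\ref{F_mon} we have $D(s')\geq D(s)-\sqrt{2n(s-s')}$ for $s'<s$.
So~\eqref{eq_gap} allows us to carry the inequality $D(s)\geq\kappa s$ from $s_0$ down to all $s>0$, and the claim follows by letting $s\to0$.

Suppose then that $\delta:=D(s)\in(0,\kappa s)$.
By~\eqref{eq_large_scale}, a minimizing sequence eventually has $\rho<R$.
Translate its points to the origin and pass to an admissible limit $\NN'$.
On $\NN'$ we have
\begin{equation}\label{eq_separated}
 d_s\geq\delta\qquad\text{wherever }\rho<2R.
\end{equation}
(By~\ref{F_mon}, two points of $\NN'$ with time difference $s$ are limits of pairs with time difference exactly $s$.)
Moreover, there is a vector $e$ of length $\delta$ such that the closed set
\[
 J:=\{t\leq0:\ 0\in N'_t,\ e\in N'_{t-s},\ \rho(0,t)\leq R\}
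\]
contains $0$.

Let $t\in J$, and let $\Sigma,\Sigma'$ be the shrinkers of tangent flows at $(0,t)$ and $(e,t-s)$, taken along the same scales.
By~\eqref{eq_separated}, $\langle a,e\rangle\leq\langle a',e\rangle$ for all $a\in\spt\Sigma$ and $a'\in\spt\Sigma'$.
By~\eqref{eq_center}, both shrinkers then lie in $e^\perp$, so both points are regular.
Near them, write $N'_{t'}$ and $N'_{t'-s}$ as graphs over $e^\perp$, in direction $e$, of functions $\phi(\cdot,t')$ and $\delta+\psi(\cdot,t')$.
By~\eqref{eq_separated} we have $\psi\geq\phi$, with equality at $(0,t)$.
The strong maximum principle gives $\psi=\phi$ in a backward neighborhood.
For $x\in N'_{t'}$ in this neighborhood, $x+e$ is therefore a point of $N'_{t'-s}$ nearest to $x$, so $e$ is normal there.
Thus $\nabla\phi=0$, and hence $\phi=\psi=0$.
These flat points are bad, so they have $\rho\leq1$.
It follows that $J$ contains an interval $(t-\eps,t]$.

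So $J=(-\infty,0]$, and every blow-down of $\NN'$ contains the point $(0,-1)$.
This contradicts Claim~\ref{Cl_blowdown} and proves~\eqref{eq_gap}.
\end{proof}

\begin{Claim}\label{Cl_improve}
At every regular point of an admissible flow we have $H>0$ and $\sigma\geq2c/\rho$.
\end{Claim}

\begin{proof}
By Claim~\ref{Cl_slide}, $H>0$ at all regular points.
Since $\rho\leq2\rho(q)$ on $P(q,\rho(q))$, induction with Lemma~\ref{Lem_gain}(a) gives
\begin{equation}\label{eq_growth}
 H\geq\kappa(1+c_0)^j\qquad\text{wherever }0<\rho\leq2^{-j},\quad j=0,1,\ldots
\end{equation}

Let $w$ be either $H$ or $\sigma+aH$ with $a\geq0$, and assume that $w\geq bH$ for some constant $b>0$.
We show that then
\begin{equation}\label{eq_mu_w}
 \mu\leq w.
\end{equation}
For $\eps>0$ consider, on the regular set,
\[
 F:=\log(\mu/w)-\eps H.
\]
Since $\mu\leq C/\rho$, the first term is bounded above where $\rho>1$, and it is at most $C'+\log(1/\rho)$ where $\rho\leq1$.
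So by~\eqref{eq_growth}, $F$ is bounded above and tends uniformly to $-\infty$ as $\rho\to0$.
Fix a regular point $q_0=(x_0,t_0)$, a number $\eta>0$ and a large $S$.
The function
\[
 G:=F-\eta\,\frac{|x|^2+2n(t+S)}{S}
\]
attains its maximum over $-S\leq t\leq t_0$ at a regular point $q$.

Near $q$ there is a smooth $\td w\geq w$ that satisfies $\td w=w$ and $\square\td w=|A|^2\td w$ at $q$.
To obtain it, extend the principal directions at $q$ by parallel transport and replace $\sigma$ by $\sum_{i\leq k_0+1}A(e_i,e_i)$.
If $\mathbf t(q)>-S$, then Lemma~\ref{Lem_mu} applies to the function $\Phi$ given by
\[
 \log\Phi=\log\td w+\eps H+\eta\,\frac{|x|^2+2n(t+S)}{S}+G(q).
\]
But $\square(|x|^2+2nt)=0$, so at $q$ we have
\[
 \square\log\Phi=|A|^2+|\nabla\log\td w|^2+\eps|A|^2H>|A|^2,
\]
a contradiction.
Hence $G(q_0)\leq\sup_{t=-S}(F-\eta|x|^2/S)$.

Now let $S\to\infty$ along a sequence for which $S^{-1/2}N_{-S}$ converges locally smoothly to a cylinder with $k\leq k_0$, as in Claim~\ref{Cl_blowdown}.
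On this cylinder $\mu\leq w$.
The ratio $\mu/w$ is scale-invariant, and a distant point $y$ contributes at most $2/|x-y|$ to $\mu$.
So for each fixed $L$ we have $F\leq o(1)$ on $N_{-S}\cap\{|x|^2\leq LS\}$.
Taking $L\geq\eta^{-1}\sup F$, we obtain $F(q_0)\leq2n\eta$.
Letting $\eta,\eps\to0$ proves~\eqref{eq_mu_w}.

The choice $w=H$ gives $|\la_i|\leq\mu\leq H$.
In particular, there is a least $a_0\geq0$ such that $\sigma+a_0H\geq0$ everywhere.
Applying~\eqref{eq_mu_w} to $\sigma+aH$ and letting $a\searrow a_0$, we find $\sigma+a_0H\geq\mu\geq H/n$.
By minimality $a_0=0$.
Lemma~\ref{Lem_gain}(b) now yields $\sigma\geq H/n\geq2c/\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_convex}]
By Claim~\ref{Cl_graph}, it suffices to show that bad points of $\MM$ do not accumulate at the given singular point.
Suppose that they do, and let $\eps_i^2>0$ be the supremum of $\rho$ over the bad points of $\MM^i$ in $P(0,1)$.
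Since $\sigma\geq2c/\rho$ on the limiting cylinder, $\eps_i\to0$.

Start at a bad point $q\in P(0,\frac12)$ of $\MM^i$.
If there is a bad point $q'\in P(q,\rho(q)/\eps_i)$ with $\rho(q')>2\rho(q)$, move to $q'$ and repeat.
As long as the previous points lie in $P(0,1)$, the total distance traveled is at most $2\eps_i$, by summing a geometric series.
So for large $i$ we never leave $P(0,1)$, and the process stops at a bad point $q_i$.

Rescale $\MM^i$ about $q_i$ by the factor $1/(2\rho(q_i))$ and pass to a limit in $\FF$.
It has $\rho(0)=\frac12$, and it is admissible by the choice of $q_i$.
By Claim~\ref{Cl_improve}, $H>0$ and $\sigma\geq2c/\rho$ at the origin.
So $q_i$ is good for large $i$, a contradiction.
\end{proof}

\end{document}
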